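# Large sets that are not sumsets: the exponent in Green's problem is 1/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** Green asked how many elements must be deleted from $\mathbb Z_p$ to leave a set that is not of the form $A+A$. The best known bounds were $\widetilde\Omega(p^{1/2})$, due to Alon, and $\widetilde O(p^{3/5})$, due to Alon and Pham. We show that the answer is $p^{1/2+o(1)}$. The upper bound holds in every finite abelian group.

## 1. Introduction

Let $G$ be an abelian group of order $n$. Let $f(G)$ be the least size of a set $T\subseteq G$ such that $G\setminus T$ is not of the form $A+A$. Define $f_k(G)$ in the same way for $k$-fold sumsets $kA=A+\dots+A$, so that $f_2=f$. Logarithms are natural unless a base is shown, implied constants are absolute, and a tilde hides powers of $\log n$.

### Previous results

Green asked for the order of $f(\mathbb Z_p)$ for $p$ prime. He proved $f(\mathbb Z_p)=\Omega(\log p)$ and, with Gowers, $f(\mathbb Z_p)=O(p^{2/3}\log^{1/3}p)$; see [1]. Alon [1] proved that, for large $p$,
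$$c_1\sqrt{p/\log p}\le f(\mathbb Z_p)\le c_2\,p^{2/3}/\log^{1/3}p. \tag{1}$$
Alon and Pham [2] improved the upper bound to $f(G)=\widetilde O(n^{3/5})$ for every $G$. Chae and Lee [5] extended this to $f_k(G)=\widetilde O(n^{(2k-1)/(4k-3)})$, and report similar independent results of Balogh, Lee and Methuku. To my knowledge these are the best upper bounds to date.

### New results

**Theorem 1.** There is an absolute constant $C$ such that, for all large $n$ and all $k\ge2$,
$$f_k(\mathbb Z_n)\le \sqrt n\,\exp\big(C(\log\log n)^3\big).$$
Moreover, every abelian group $G$ of order $n$ satisfies
$$f_k(G)\le\sqrt n\,\exp\big(C(\log n)^{2/3}\log\log n\big).$$

Together with the lower bound in (1), this determines the exponent in Green's problem:
$$f(\mathbb Z_p)=p^{1/2+o(1)}.$$
It also improves the exponent of [5] for every $k$. The main step is the following.

**Theorem 2.** There is an absolute constant $C$ such that, for $n\ge16$ and $1\le s\le n$, some set $S\subseteq\mathbb Z_n$ with
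$$|S|\le \frac ns\exp\big(C(\log\log n)^3\big)$$
meets $A+B$ for all $A,B\subseteq\mathbb Z_n$ with $|A|,|B|\ge s$.

In particular, the Cayley sum graph generated by $S$ has independence number less than $s$. Theorem 2 is optimal up to the exponential factor. Indeed, if $s$ is an integer with $s|S|\le n-s$, we can take any $A$ of size $s$ and choose $B$ outside $S-A$. For comparison, the known bound for random sets gives $|S|=\widetilde O(n/s^{2/3})$ [2, 5], and eigenvalues give $\widetilde O((n/s)^2)$.

Our set $S$ is highly structured. We do not prove Alon's conjecture on the independence number of *random* Cayley graphs (see [2]). We also leave open whether $f(\mathbb Z_p)=\widetilde O(\sqrt p)$.

### Method

Our argument resembles the fingerprint-and-container scheme that Campos [4] used for sumsets. There, a short fingerprint determines a container, and supersaturation shows that any container which is still too large can be refined. Refinement is iterated along a shallow tree, making progress on one of two sides at each step, and one sums over the leaves.

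Campos's fingerprints consist of about $\sqrt{|A+A|}$ group elements. The same square root is one of the two terms that produce the exponent $3/5$ in [2]. Our fingerprints are sets of small primes. They specify a modulus $Q$, and hence the period of a container for $A$. The container is $A+Q\mathbb Z$ when $A$ is sparse, and $A+\frac1Q\mathbb Z$, viewed on the circle, when $A$ is dense. In either case the problem passes to $\mathbb Z_Q$ with $Q\le n^{4/5}$. The resulting tree has depth $O(\log\log n)$ and degree $\exp(O((\log\log n)^2))$.

The way we select fingerprints comes from pseudorandomness. It uses Nisan–Wigderson designs [7], as in Trevisan [10], in the weak form of Raz, Reingold and Vadhan [8]. It also uses the idea of Ta-Shma, Umans and Zuckerman [9] that the "advice" in Trevisan's argument is a lossless condenser. The use of extractors to beat eigenvalue bounds goes back to Wigderson and Zuckerman [11]. Our supersaturation estimates are an entropy form of Gallagher's larger sieve [6] and its Fourier dual. Everything needed from these works is proved below.

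## 2. Blockers

For real $s>0$, call $S\subseteq G$ an *$s$-blocker* if $S$ meets $A+B$ whenever $|A|,|B|\ge s$. For $s>|G|$ the empty set qualifies. Let $\Lambda(G)$ be the least number such that, for every $s>0$, there is an $s$-blocker of size at most $\Lambda(G)|G|/s$.

It suffices to check integers $1\le s\le|G|$ and sets of size exactly $s$. Clearly $1\le\Lambda(G)\le|G|$. Theorem 2 is an upper bound on $\Lambda(\mathbb Z_n)$.

We need the standard eigenvalue bound (cf. [3]).

**Lemma 3.** For $K\ge1$, an abelian group of order $n$ has an $(n/K)$-blocker of size at most $5K^2\log(4n)$.

*Proof.* Choose $t=\lceil4K^2\log(4n)\rceil$ independent uniform elements $x_i$. For a nontrivial character $\chi$, Hoeffding's inequality for the real and imaginary parts gives
$$\mathbb P\Big(\Big|\tfrac1t\sum_i\chi(x_i)\Big|\ge 1/K\Big)\le4e^{-t/(4K^2)}\le 1/n.$$
So we may fix the $x_i$ such that all $n-1$ of these averages have modulus less than $1/K$.

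Let $A,B$ have densities $\alpha,\beta\ge1/K$. With normalized convolution, Fourier inversion, Cauchy–Schwarz and Parseval give
$$\tfrac1t\sum_i 1_A*1_B(x_i)>\alpha\beta-\sqrt{\alpha\beta}/K\ge0.$$
Hence some $x_i$ lies in $A+B$. ∎

## 3. A small family of fingerprints

Let $I=\{0,1\}^\ell$ with $\ell\ge1$, and let $r\ge100$ be real. For a function $h$ on subsets of $I$, write $\partial_uh(U)=h(U\cup\{u\})-h(U)$. Let $\mathbb E_u$ denote the average over $u\in I$.

Call a pair of functions $h:2^I\to[0,r]$ and $w:2^I\to[0,1]$ *$r$-admissible* if:

* **(F1)** $\partial_uh(U)\ge\partial_uh(U')$ whenever $U\subseteq U'$ and $u\in I$;
* **(F2)** $\mathbb E_u\,\partial_uh(U)\ge w(U)-0.02$ whenever $|U|\le1.6r$;
* **(F3)** $w(U)\ge0.99$ whenever $|U|\le r-2$.

Here $h$ is a bounded potential, and $w(U)$ will be the proportion of a set that the fingerprint $U$ has not yet resolved. Condition (F2) plays the role of supersaturation.

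**Lemma 4.** There is a family $\mathcal U$ of at most $2r\cdot2^{101\ell^2}$ subsets of $I$, each of size at most $1.6r$, with the following property. For any two $r$-admissible pairs $(h,w)$ and $(h',w')$, some $U\in\mathcal U$ satisfies $w(U)\le1/2$ and $w'(U)\le1/2$.

*Proof.* Put $m=\lceil1.5r\rceil$ and $m_0=\lceil0.97r\rceil$. Then $m\le1.51r$ and $m-m_0\ge0.52r$.

*The design.* A *transversal* of the grid $\Omega=[\ell]\times[101\ell]$ is a set with exactly one point in each of the $\ell$ rows. If $D$ is a fixed transversal and $D'$ is a uniformly random one, then
$$\mathbb E\,2^{|D\cap D'|}=\Big(1+\frac1{101\ell}\Big)^\ell\le e^{1/101}\le1.01.$$
We can therefore choose transversals $D_1,\dots,D_m$ one at a time so that
$$\sum_{i<j}2^{|D_i\cap D_j|}\le1.01(j-1)\qquad\text{for all }j.$$

*The family.* For $y\in\{0,1\}^\Omega$, let $u_j(y)\in I$ be the restriction of $y$ to $D_j$, read in row order. Define
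$$U_j(y)=\{u_i(y'):\ i<j,\ \text{and } y'\text{ agrees with }y\text{ outside }D_j\}.$$
These sets have three properties.

1. $U_j(y)\supseteq\{u_1(y),\dots,u_{j-1}(y)\}$.
2. $|U_j(y)|\le1.01(j-1)\le1.6r$, because the index $i$ contributes at most $2^{|D_i\cap D_j|}$ elements.
3. For uniformly random $y$, the element $u_j(y)$ is uniform on $I$ and independent of $U_j(y)$. This holds because $U_j(y)$ depends only on the coordinates outside $D_j$.

Let $\mathcal U=\{U_j(y):m_0<j\le m,\ y\in\{0,1\}^\Omega\}$. It satisfies the stated size bounds.

*The estimate.* Let $(h,w)$ be $r$-admissible. By property 1 and (F1), for every $y$,
$$r\ge h(\{u_1,\dots,u_m\})-h(\emptyset)=\sum_{j=1}^m\partial_{u_j}h(\{u_1,\dots,u_{j-1}\})\ge\sum_{j=1}^m\partial_{u_j}h(U_j).$$
Average over $y$. Properties 2 and 3 and (F2) give
$$\sum_{j=1}^m\mathbb E_y\,w(U_j)\le r+0.02m\le1.0302r.$$
For $j\le m_0$ we have $|U_j|\le1.01\cdot0.97r\le r-2$, so $w(U_j)\ge0.99$ by (F3). These terms contribute at least $0.9603r$. The terms with $j>m_0$ therefore sum to at most $0.07r$.

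Thus, for uniform $y$ and uniform $j\in\{m_0+1,\dots,m\}$, the mean of $w(U_j(y))$ is at most $0.07/0.52<1/4$. The same holds for $w'$. So some $U\in\mathcal U$ has $w(U)+w'(U)<1/2$. ∎

## 4. Two supersaturation lemmas

Let $z$ be a power of $2$ exceeding a large absolute constant. Set
$$q=z^{300},\qquad \eta=z^{-297},\qquad \ell=299\log_2z,\qquad\text{so that } |I|=z^{299}.$$
Let $G$ have order $n\le2^z$. We treat two kinds of group in parallel. Only the first is needed for Theorem 2 and for Green's problem.

**Cyclic case: $G=\mathbb Z_n$.** Represent the elements of $G$ by $0,\dots,n-1$. By Chebyshev's estimate we can choose distinct primes $p_u\le q$ for $u\in I$. For $x\in\mathbb Z$, let $\varphi_u(x)=x\bmod p_u$.

**Vector case: $G=\mathbb F_p^d$ with $p\le z$ prime.** Choose a field $F$ of characteristic $p$ with $z^{299}\le|F|\le q$, and distinct elements $\theta_u\in F$ for $u\in I$. View $x\in G$ as a polynomial over $\mathbb F_p$ of degree less than $d$, and let $\varphi_u(x)=x(\theta_u)$.

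For $U\subseteq I$, let $G_U$ be the image of the homomorphism $\varphi_U=(\varphi_u)_{u\in U}$. In the cyclic case $G_U\cong\mathbb Z_{Q_U}$, where $Q_U=\prod_{u\in U}p_u$. In the vector case $G_U$ is an $\mathbb F_p$-vector space. In both cases $|G_U|\le q^{|U|}$.

Let $x$ be a nonzero integer with $|x|\le n^4$ in the cyclic case, or a nonzero element of $G$ in the vector case. Then $x$ has at most $4z\le\eta|I|$ prime factors or roots, respectively. Hence
$$\mathbb P_u\big(\varphi_u(x)=0\big)\le\eta. \tag{2}$$

### Sparse sets

**Lemma 5.** Let $A\subseteq G$ and suppose that $r=\log_q|A|\ge100$. There is an $r$-admissible pair $(h,w)$ such that $w(U)\le1/2$ implies $|\varphi_U(A)|\ge|A|/(2q)$.

*Proof.* Let $X$ be uniform on $A$, and put $h(U)=H(\varphi_U(X))/\log q\in[0,r]$, where $H$ is Shannon entropy. Partition $A$ into classes according to the value of $\varphi_U$. Let $w(U)$ be the proportion of $A$ lying in classes of size greater than $q$. If $w(U)\le1/2$, there are at least $|A|/(2q)$ classes, as required.

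(F1) holds because $\partial_uh(U)\log q=H(\varphi_u(X)\mid\varphi_U(X))$, and further conditioning cannot increase entropy.

For (F2), let $E$ be a class with $|E|>q$. By (2), two independent uniform elements of $E$ have the same image under a random $\varphi_u$ with probability at most $1/|E|+\eta\le2\eta$. Entropy is at least minus the logarithm of the collision probability. By Jensen's inequality,
$$\mathbb E_uH(\varphi_u(X)\mid X\in E)\ge\log\frac1{2\eta}\ge296\log z.$$
Averaging over the classes gives $\mathbb E_u\partial_uh(U)\ge\frac{296}{300}w(U)\ge w(U)-0.02$.

For (F3), if $|U|\le r-2$ then there are at most $|A|/q^2$ classes. Those of size at most $q$ cover at most $|A|/q$ points, so $w(U)\ge1-1/q$. ∎

### Dense sets

We now dualize. Define a group $\Gamma$ with Haar probability measure, subgroups $V_u\le\Gamma$, and for each $A\subseteq G$ a set $\widetilde A\subseteq\Gamma$ of measure $|A|/n$.

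* In the cyclic case, $\Gamma=\mathbb R/\mathbb Z$, $V_u=\frac1{p_u}\mathbb Z/\mathbb Z$, and $\widetilde A=\bigcup_{a\in A}[\frac an,\frac{a+1}n)$.
* In the vector case, $\Gamma=G$, $V_u=(\ker\varphi_u)^\perp$ for the standard bilinear form, and $\widetilde A=A$.

Characters of $\Gamma$ are indexed by $\xi\in\mathbb Z$ or $\xi\in G$, respectively. The character indexed by $\xi$ is trivial on $V_u$ exactly when $\varphi_u(\xi)=0$. The subgroup $V_U=\sum_{u\in U}V_u$ equals $\frac1{Q_U}\mathbb Z/\mathbb Z$ or $(\ker\varphi_U)^\perp$, respectively. In both cases $V_U\cong G_U$.

**Lemma 6.** Let $A\subseteq G$, let $K=n/|A|\le\sqrt n$, and suppose that $r=\log_qK\ge100$. There is an $r$-admissible pair $(h,w)$ such that $w(U)\le1/2$ implies that the set
$$P_U(A)=\Big\{x\in\Gamma:\ |(x+V_U)\cap\widetilde A|\ge\frac{|V_U|}{4K}\Big\}$$
has measure at least $1/(4q)$.

*Proof.* Let $M_u$ be the operator that averages a function over cosets of $V_u$. Put
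$$g_U(x)=K\,\frac{|(x+V_U)\cap\widetilde A|}{|V_U|}.$$
Then $g_U$ is a probability density, $g_U\le K$, and $M_ug_U=g_{U\cup\{u\}}$. Write $\mathcal D(g)=\int g\log g$, so that $0\le\mathcal D(g_U)\le\log K$. Define
$$h(U)=\frac{\log K-\mathcal D(g_U)}{\log q}\in[0,r],\qquad w(U)=\int_{\{g_U>q\}}g_U.$$
Note that $P_U(A)=\{g_U\ge1/4\}$. If $w(U)\le1/2$, then
$$\tfrac12\le\int_{\{g_U\le q\}}g_U\le\tfrac14+q\cdot\operatorname{meas}(P_U(A)),$$
which is the stated conclusion. It remains to check admissibility.

*(F1).* Since $M_ug$ is constant on cosets of $V_u$,
$$\Phi_u(g):=\mathcal D(g)-\mathcal D(M_ug)=\int g\log\frac g{M_ug}.$$
This functional is nonnegative and translation invariant. It is convex because $(a,b)\mapsto a\log(a/b)$ is jointly convex. If $U\subseteq U'$, then $g_{U'}$ is an average of translates of $g_U$, so $\Phi_u(g_{U'})\le\Phi_u(g_U)$. As $\partial_uh(U)\log q=\Phi_u(g_U)$, this proves (F1).

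*(F3).* If $|U|\le r-2$, the support of $g_U$ has measure at most $q^{|U|}/K\le q^{-2}$. Hence $1-w(U)\le1/q$.

*(F2).* Let $|U|\le1.6r$ and $g=g_U$. In the cyclic case $Q_U\le K^{1.6}\le n$, and $g$ is constant on each cell $[\frac iN,\frac{i+1}N)$, where $N=nQ_U\le n^2$.

Let $\psi$ be a probability density on $\Gamma$, assumed in the cyclic case to be constant on these cells. We claim that
$$\mathbb E_u\|M_u\psi\|_2^2\le2+\eta\|\psi\|_2^2. \tag{3}$$
By Parseval, the left side equals $\sum_\xi|\widehat\psi(\xi)|^2\,\mathbb P_u(\varphi_u(\xi)=0)$. The term $\xi=0$ equals $1$. The frequencies covered by (2) contribute at most $\eta\|\psi\|_2^2$. In the cyclic case the frequencies $|\xi|>n^4$ remain. Integrating cell by cell gives $|\widehat\psi(\xi)|\le N/(\pi|\xi|)$, so these contribute at most $2N^2/(\pi^2n^4)<1$. This proves (3).

Now partition $\Gamma$ into the level sets
$$E_0=\{g\le q\},\qquad E_i=\{2^{i-1}q<g\le2^iq\}\quad(1\le i\le z).$$
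Let $w_i=\int_{E_i}g$ and $\psi_i=g1_{E_i}/w_i$, omitting indices with $w_i=0$. The $\psi_i$ have disjoint supports, so
$$\mathcal D(g)=\sum_iw_i\mathcal D(\psi_i)+\sum_iw_i\log w_i\ge\sum_iw_i\mathcal D(\psi_i)-\log(z+1).$$
Convexity gives $\mathcal D(M_ug)\le\sum_iw_i\mathcal D(M_u\psi_i)$. Therefore
$$\Phi_u(g)\ge\sum_iw_i\Phi_u(\psi_i)-\log(z+1). \tag{4}$$

Fix $i\ge1$ and put $\beta=2^iq/w_i\ge q$. On its support, $\psi_i$ takes values in $(\beta/2,\beta]$. Thus $\mathcal D(\psi_i)\ge\log(\beta/2)$ and $\|\psi_i\|_2^2\le\beta$. Using Jensen's inequality twice, then (3) and $\eta\beta\ge z^3\ge2$, we get
$$\mathbb E_u\mathcal D(M_u\psi_i)\le\log\mathbb E_u\|M_u\psi_i\|_2^2\le\log(2+\eta\beta)\le\log(2\eta\beta).$$
Hence $\mathbb E_u\Phi_u(\psi_i)\ge\log\frac1{4\eta}\ge296\log z$.

The term $i=0$ in (4) is nonnegative, $\sum_{i\ge1}w_i=w(U)$, and $\log(z+1)\le2\log z$. So
$$\mathbb E_u\partial_uh(U)\ge\frac{296\,w(U)-2}{300}\ge w(U)-0.02.\qquad∎$$

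## 5. The recursion

**Proposition 7.** Let $G$ and $z$ be as in Section 4. Let $\Lambda^*$ be the maximum of $\Lambda(G')$ over groups $G'$ of the same kind (cyclic, or vector spaces over the same $\mathbb F_p$) with $|G'|\le n^{4/5}$. Then
$$\Lambda(G)\le\exp\big(O(\log^2z)\big)\,\Lambda^*.$$

*Proof.* Fix an integer $1\le s\le n$ and put $K=n/s$. We need an $s$-blocker of size at most $\exp(O(\log^2z))\Lambda^*K$.

If $s<q^{100}$, take $G$ itself, which has size $sK\le q^{100}K$. If $K<q^{100}$, Lemma 3 gives a blocker of size at most $5q^{100}\log(4n)\,K$. Both bounds suffice.

Otherwise $r=\log_q\min(s,K)$ satisfies $100\le r\le z$. Let $\mathcal U$ be the family from Lemma 4. Then $|\mathcal U|\le\exp(O(\log^2z))$, and each $U\in\mathcal U$ satisfies
$$|G_U|=|V_U|\le\min(s,K)^{1.6}\le n^{4/5}.$$
For each $U\in\mathcal U$ we construct a set $S_U\subseteq G$ of size at most $z^{O(1)}\Lambda^*K$. We then show that, for any $A,B$ of size $s$, some $S_U$ meets $A+B$. The union of the $S_U$ is therefore the required blocker.

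**Case 1: $s\le K$.** Choose an $\frac{s}{2q}$-blocker $T_U\subseteq G_U$ with $|T_U|\le2q\Lambda^*|G_U|/s$. In the vector case, put $S_U=\varphi_U^{-1}(T_U)$. In the cyclic case, put
$$S_U=\{x\bmod n:\ 0\le x<2n,\ \varphi_U(x)\in T_U\}.$$
In both cases $|S_U|\le(3n/|G_U|)\,|T_U|\le6q\Lambda^*K$.

Given $A$ and $B$, Lemmas 4 and 5 provide $U\in\mathcal U$ such that $\varphi_U(A)$ and $\varphi_U(B)$ both have size at least $s/(2q)$. So there are $a\in A$ and $b\in B$ with
$$\varphi_U(a+b)=\varphi_U(a)+\varphi_U(b)\in T_U.$$
In the cyclic case $a+b$ here is the integer sum, which lies in $[0,2n)$. Thus $S_U$ meets $A+B$.

**Case 2: $K<s$.** Then $K\le\sqrt n$. Let $\Gamma_U=\frac1{nQ_U}\mathbb Z/\mathbb Z$ in the cyclic case, and $\Gamma_U=G$ in the vector case. This is a subgroup of $\Gamma$ of order at most $n^2$. Choose

* a $\frac{|\Gamma_U|}{4q}$-blocker $R_U\subseteq\Gamma_U$ with $|R_U|\le80q^2\log(4n^2)$, using Lemma 3;
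* a $\frac{|V_U|}{4K}$-blocker $T_U\subseteq V_U$ with $|T_U|\le4\Lambda^*K$.

In the vector case, put $S_U=R_U+T_U$. In the cyclic case, put
$$S_U=\{(\lfloor ny\rfloor-\varepsilon)\bmod n:\ y\in R_U+T_U,\ \varepsilon\in\{0,1\}\}.$$
Then $|S_U|\le2|R_U||T_U|\le z^{O(1)}\Lambda^*K$.

Given $A$ and $B$, Lemmas 4 and 6 provide $U\in\mathcal U$ such that $P_U(A)$ and $P_U(B)$ both have measure at least $1/(4q)$. In the cyclic case these sets are unions of half-open cells of length $1/(nQ_U)$ with left endpoints in $\Gamma_U$. So in both cases each set contains at least $|\Gamma_U|/(4q)$ points of $\Gamma_U$. Hence there are $x\in P_U(A)$ and $x'\in P_U(B)$ with $x+x'\in R_U$.

The sets $\{v\in V_U:x+v\in\widetilde A\}$ and $\{v'\in V_U:x'+v'\in\widetilde B\}$ both have size at least $|V_U|/(4K)$. They therefore contain elements $v$ and $v'$ with $v+v'\in T_U$. Thus
$$y=(x+v)+(x'+v')\in(\widetilde A+\widetilde B)\cap(R_U+T_U).$$
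This finishes the vector case. In the cyclic case, $ny\in[a+b,a+b+2)$ modulo $n$ for some $a\in A$ and $b\in B$. So $a+b$ is congruent to $\lfloor ny\rfloor$ or $\lfloor ny\rfloor-1$, and it lies in $S_U$. ∎

**Corollary 8.** Let $N\ge16$. Then
$$\log\Lambda(\mathbb Z_n)=O\big((\log\log N)^3\big)\quad\text{for }n\le N,$$
$$\log\Lambda(\mathbb F_p^d)=O\big((\log p+\log\log N)^2\log\log N\big)\quad\text{for }p^d\le N.$$

*Proof.* Take the least permitted $z$ with $z\ge\log_2N$, and also $z\ge p$ in the vector case. Apply Proposition 7 repeatedly with this same $z$. After $j$ steps the groups have order at most $N^{(4/5)^j}$, which is less than $2$ for some $j=O(\log\log N)$. The trivial group has $\Lambda=1$. ∎

The first bound, with $N=n$, proves **Theorem 2**.

## 6. Arbitrary abelian groups

For general groups we only need to meet translates of $A+A$. This property can be assembled along a chain of subgroups.

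**Lemma 9.** Let $0=G_0\le G_1\le\dots\le G_t=G$, let $n=|G|$, and put $\lambda=1+\log_2n$. For each $s>0$ there is a set $S\subseteq G$ with
$$|S|\le(2\lambda^2)^t\,\frac ns\prod_{i=1}^t\Lambda(G_i/G_{i-1})$$
that meets $c+A+A$ for all $c\in G$ and all $A\subseteq G$ with $|A|\ge s$.

*Proof.* Call a set *$(s_1,\dots,s_i)$-regular* if, for each $j\le i$, every $G_j$-coset that meets the set contains exactly $s_j$ cosets of $G_{j-1}$ that meet it.

We first pass from $A$ to a regular subset. Suppose we have an $(s_1,\dots,s_{i-1})$-regular subset, so that all its occupied $G_{i-1}$-cosets contain the same number of its points. Classify the occupied $G_i$-cosets by their number of occupied $G_{i-1}$-cosets, rounded down to a power of two. Keep the class containing the most points, and call its power of two $s_i$. Then discard whole $G_{i-1}$-cosets until exactly $s_i$ remain in each retained $G_i$-coset. This keeps at least a $1/(2\lambda)$ fraction of the points.

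After $t$ steps we have an $(s_1,\dots,s_t)$-regular set $A'\subseteq A$ with
$$s_1\cdots s_t=|A'|\ge s/(2\lambda)^t.$$

There are at most $\lambda^t$ tuples of powers of two in $[1,n]$ whose product is at least $s/(2\lambda)^t$. For each such tuple, let $S_i\subseteq G_i$ be a set of representatives for a smallest $s_i$-blocker in $G_i/G_{i-1}$. Let $S$ be the union of the sets $S_1+\dots+S_t$ over these tuples. It satisfies the size bound.

Now take the tuple belonging to $A'$. We show by downward induction on $i$ that there are $a,a'\in A'$ and $\sigma\in S_{i+1}+\dots+S_t$ with
$$x:=c+a+a'-\sigma\in G_i.$$
For $i=t$ this is trivial, with $\sigma=0$. Suppose it holds for some $i\ge1$. The sets $x+((A'-a)\cap G_i)$ and $(A'-a')\cap G_i$ each have $s_i$ distinct images in $G_i/G_{i-1}$. So there are $b,b'\in A'$ and $\sigma_i\in S_i$ with
$$x+(b-a)+(b'-a')-\sigma_i\in G_{i-1}.$$
The left side equals $c+b+b'-(\sigma+\sigma_i)$, which completes the step. The case $i=0$ proves the lemma. ∎

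**Proposition 10.** Let $G$ be an abelian group of order $n\ge16$, and let $s>0$. There is a set of size at most
$$\frac ns\exp\big(O((\log n)^{2/3}\log\log n)\big)$$
that meets $c+A+A$ for all $c\in G$ and all $A\subseteq G$ with $|A|\ge s$.

*Proof.* Put $P=\exp((\log n)^{1/3})$. In the invariant factor decomposition of $G$, let $G'$ be the sum of the cyclic factors of order at most $P$. The exponent of $G'$ is then at most $P$. Write it as a product of primes $p_1\cdots p_b$, where $b\le\log_2P$.

The successive quotients of the chain
$$G'\ge p_1G'\ge p_1p_2G'\ge\dots\ge0$$
are vector spaces over $\mathbb F_{p_1},\dots,\mathbb F_{p_b}$. Since $\sum_i\log p_i\le\log P$, Corollary 8 bounds the sum of their values of $\log\Lambda$ by
$$O\big((\log^2P+b(\log\log n)^2)\log\log n\big)=O\big((\log n)^{2/3}\log\log n\big).$$

The remaining quotient is $G/G'\cong\mathbb Z_{n_1}\times\dots\times\mathbb Z_{n_d}$ with all $n_j>P$, so $d\le(\log n)^{2/3}$. Put $N=\prod_j(2n_j)\le n^2$. Define an injection $\iota:G/G'\to\mathbb Z_N$ by
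$$\iota(x)=\sum_jx_j\prod_{i<j}(2n_i),\qquad 0\le x_j<n_j.$$
Let $\kappa:\mathbb Z_N\to G/G'$ read off the digits in the mixed base $(2n_1,\dots,2n_d)$ and reduce the $j$th digit modulo $n_j$. No carries occur in $\iota(x)+\iota(y)$, so $\kappa(\iota(x)+\iota(y))=x+y$. Hence $\kappa$ maps blockers to blockers with the same threshold, and
$$\Lambda(G/G')\le2^d\Lambda(\mathbb Z_N)\le\exp\big(O((\log n)^{2/3})\big).$$

Apply Lemma 9 to the whole chain. Its length is $t=b+1$, so the factor $(2\lambda^2)^t$ is at most $\exp(O((\log n)^{1/3}\log\log n))$. ∎

## 7. Proof of Theorem 1

We finish with the counting argument used in [1, 2]. Put $s=\lceil\sqrt n\rceil$. Take $S$ from Theorem 2 if $G$ is cyclic, and from Proposition 10 otherwise. In either case $S$ meets every translate of $A+A$ with $|A|\ge s$.

The set $kA$ contains a translate of $A+A$. So if $kA$ is disjoint from $S$, then $|A|<s$. It follows that at most $\sum_{i<s}\binom ni\le n^s$ different $k$-fold sumsets are disjoint from $S$.

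For large $n$ we can choose $W\subseteq G\setminus S$ with $|W|=\lfloor s\log_2n\rfloor+1$. The sets $G\setminus(S\cup W')$, for $W'\subseteq W$, are distinct and disjoint from $S$. There are $2^{|W|}>n^s$ of them, so one is not a $k$-fold sumset. Therefore
$$f_k(G)\le|S|+|W|=|S|+O(\sqrt n\log n),$$
which gives both bounds of Theorem 1. ∎
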